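# Price of Few Rounds: Interaction Barriers in Learning Linear Classifiers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how many rounds of interaction are needed to learn a linear classifier from statistical queries, locally private messages, or short messages. One round is known to be insufficient, and Dagan and Feldman (2020) asked whether a few rounds suffice. For linear separators on $\{0,1\}^d$, we prove that an $r$-round private protocol needs $2^{\Omega(d/r)}/\mathrm{poly}(d)$ users even to learn weakly. Polynomially many users therefore require $\Omega(d/\log d)$ rounds. For separators with margin $\gamma$ and target error $\gamma$, every constant number of rounds requires $\exp(\gamma^{-\Omega(1)})$ users, and polynomially many users require $\Omega(\log(1/\gamma))$ rounds. We also obtain multi-round lower bounds for decision lists and hinge loss minimization. The bounds are unconditional, allow arbitrary output classifiers, and cover fully interactive protocols.

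## 1 Introduction

When data are held by many users, a learning procedure spends two resources: samples and rounds of interaction. Samples are often plentiful, while each round costs a full exchange with the population. The known procedures for linear classification under local privacy use polynomially many rounds. We ask whether this is necessary, for two standard versions of the problem.

The first version is learning a linear separator on $\{0,1\}^d$ under an unknown distribution. It can be solved with polynomially many adaptive statistical queries (Blum et al., 1998; Dunagan and Vempala, 2004), and hence under local privacy (Kasiviswanathan et al., 2011). Daniely and Feldman (2019) showed that a single round requires $2^{\Omega(d)}$ users.

The second version assumes a margin $\gamma$. Here the perceptron gives a private protocol with $O(\gamma^{-2})$ rounds. Dagan and Feldman (2020) showed that a single round requires $\exp(\gamma^{-\Omega(1)})$ users.

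Dagan and Feldman left open whether a small number of rounds suffices, and noted that no multi-round lower bound was known even for the first version. They also cautioned that general multi-round private protocols are stronger than statistical queries, so a query lower bound would not be enough.

We prove multi-round lower bounds for both versions. Write $L=\ln(1/\gamma)$ and fix the privacy level.

(i) For separators on $\{0,1\}^d$, error $0.49$ with polynomially many users requires $\Omega(d/\log d)$ rounds.

(ii) With margin $\gamma$ and error $\gamma$, a protocol with $r=O(L/\ln L)$ rounds requires $\exp(\gamma^{-\Omega(1/r)})$ users. Polynomially many users require $\Omega(L)$ rounds.

(iii) With margin $\gamma$ and error $0.49$, polynomially many users require $\Omega(L/\ln^2L)$ rounds.

By (i), the round complexity of the first version is $d^{\Theta(1)}$. For the second version, (ii) and (iii) exclude every constant number of rounds. They do not decide whether $\mathrm{polylog}(1/\gamma)$ rounds suffice.

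Our method is related to the lower bounds of Fan, Liu, Wang and Yang (2018) for sparse mixtures. They fix a query, collect the alternatives that it detects, and bound their number through the $\chi^2$-divergence of a mixture localized to that collection. The oracle can then answer as if the null were true. This refines the correlation arguments of Blum et al. (1994) and Feldman et al. (2013). A single null cannot work for us, since our problems are learnable with polynomially many queries. We use a sequence of nulls instead, each revealing one more part of the parameter, and apply a second-moment bound in every round.

Other multi-round results concern different problems or restricted algorithms. Kasiviswanathan et al. (2011) separate one round from two with a masked parity class. Joseph, Mao and Roth (2020) obtain a round hierarchy for sequentially interactive protocols from pointer chasing. Smith, Thakurta and Upadhyay (2017) treat convex optimization with neighborhood-based oracles. Revealing one hidden vector per round is a familiar device from Nemirovski (1994).

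Our constructions also borrow from earlier work. Separators built from random integer weights appear in Goldmann, Håstad and Razborov (1992). Geometrically weighted alternating levels appear in Beigel (1994), and hiding a bit among several candidates follows Sherstov (2011). Diakonikolas and Kane (2022) use polynomials that control the bulk of a moment-matching distribution and fail only on its tails. The new ingredient is to let the failure at one level be corrected by a hidden parity at the preceding level. This keeps the labels noiseless and forces the levels to be discovered in order.

The paper makes two contributions.

(i) It gives, to our knowledge, the first lower bounds beyond one round for learning linear separators, large-margin separators and decision lists.

(ii) It gives one criterion that yields such bounds for statistical queries, fully interactive local privacy and bounded communication.

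## 2 Background

We describe the protocols first and then the learning problems.

### 2.1 Computational Model

Let $P$ be the law of a labeled example $(X,Y)\in\mathcal X\times\{\pm1\}$. Write $P\phi=\mathbb E_P\phi(X,Y)$ and $\mathrm{err}_P(h)=P(h(X)\ne Y)$.

**Definition 2.1.** An *$r$-round protocol of size $N$* is a randomized procedure of one of three kinds.

(i) *Statistical queries* (Kearns, 1998). In each round it submits a batch of functions $\phi:\mathcal X\times\{\pm1\}\to[-1,1]$, chosen using earlier answers. For each it receives an arbitrary number within $\tau$ of $P\phi$. It makes at most $T$ queries in total, and $N=T/\tau$.

(ii) *Local privacy.* There are $n$ users with independent examples from $P$. In each round they simultaneously broadcast messages from a countable set. A message may depend on the user's example and private coins, on public coins, and on all earlier rounds. For each value of the public coins, changing one user's example arbitrarily changes the probability of any transcript by a factor of at most $e^\alpha$. Here $N=ne^\alpha$.

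(iii) *Bounded communication.* As in (ii), but without the privacy requirement. Messages are bit strings whose lengths are determined by the public coins and earlier rounds. Each user sends at most $b$ bits in total, and $N=n^22^b$.

After the last round the protocol outputs a classifier $h:\mathcal X\to\{\pm1\}$. It *learns a family with error $\epsilon$* if $\mathrm{err}_P(h)\le\epsilon$ with probability at least $2/3$, for every $P$ in the family and, in case (i), every valid oracle.

Neither computation nor the form of $h$ is restricted. In (ii) and (iii), a user may speak in every round.

### 2.2 Linear Separators and Decision Lists

The family of *linear separators on $\{0,1\}^d$* consists of all $P$ under which $Y=\mathrm{sign}(\langle w,X\rangle-c)$ almost surely, for some $w$ and $c$. A *decision list* tests a sequence of single coordinates and outputs the label attached to the first test that succeeds. Its family is defined in the same way.

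### 2.3 Large-Margin Classifiers

Let $\mathcal X$ be the unit ball of $\mathbb R^d$. We say that $P$ has *margin $\gamma$* if some unit vector $w$ satisfies $Y\langle w,X\rangle\ge\gamma$ almost surely.

## 3 Main Results for Linear Separators

### 3.1 Lower Bounds

**Theorem 3.1.** Let $r\ge1$ and $H=2^{d/(2r+14)}$. Every $r$-round protocol that learns linear separators on $\{0,1\}^d$ with error $\frac12-21\sqrt d/H$ has size
$$N>\frac{H}{300\,d}.$$

The proof is in §5.2. In particular, a protocol of size $N\ge d$ with error $0.49$ needs $\Omega(d/\log N)$ rounds, provided $\log N$ is at most a small constant multiple of $d$. For $r=1$ we recover the $2^{\Omega(d)}$ bound of Daniely and Feldman (2019).

The hard distributions have a simple form. Fix $w\in\{0,\dots,2^p-1\}^m$, draw $G\in\{0,1\}^m$ and $Y\in\{\pm1\}$ uniformly and independently, and put
$$V=\langle w,G\rangle+\mathbf 1\{Y=1\},\qquad X=(G,\text{ binary digits of }V). \tag{3.1}$$
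We pad $X$ with zeros to length $d$. Then $Y=\mathrm{sign}(V-\langle w,G\rangle-\frac12)$, which is a linear separator in $X$.

### 3.2 Upper Bounds

The polynomial query algorithms cited in §1 use $\mathrm{poly}(d)$ rounds for all linear separators. On the family (3.1), the exponent $d/r$ in Theorem 3.1 is of the correct order.

**Proposition 3.2.** For the family (3.1), an $r$-round statistical query protocol of size $2rm^2\,2^{\lceil(p+2)/r\rceil}$ recovers $w$ exactly.

The proof is in §5.5.

## 4 Main Results for Large-Margin Classifiers

The weights in (3.1) are exponentially large. A polynomial margin calls for a different construction.

### 4.1 Lower Bounds

**Theorem 4.1.** There is an absolute constant $\gamma_0>0$ with the following property. Let $\gamma\le\gamma_0$, $d\ge\gamma^{-2}$ and $L=\ln(1/\gamma)$. Suppose an $r$-round protocol of size $N$ learns all distributions of margin $\gamma$ with error $\epsilon$.

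(i) If $\epsilon\le\gamma$ and $r\le L/(26\ln L)$, then $\ln N\ge\gamma^{-1/(13r)}/20$.

(ii) If $\epsilon\le\gamma$ and $r\le L/48$, then $\ln N\ge L^2/(45r)$.

(iii) If $\epsilon\le\frac12-\frac1L$ and $r\le L/(600\ln^2L)$, then $\ln N\ge L^2/(800\,r\ln^2L)$.

The proof is in §5.3. For $N\le\gamma^{-C}$ with $C\ge1$, part (ii) forces $r\ge L/(48C)$ and part (iii) forces $r\ge L/(800\,C\ln^2L)$. For a single round, the theorem of Dagan and Feldman (2020) is stronger, since it is exponential even at error close to $1/2$.

### 4.2 Implications for Decision Lists and Hinge Loss

The same construction applies to short decision lists.

**Theorem 4.2.** Let $d$ be sufficiently large and $r\le(\ln d)/40$. Every $r$-round protocol that learns decision lists of length at most $\ln d$ on $\{0,1\}^d$ with error $1/d$ has $\ln N\ge(\ln d)^2/(63r)$.

It also applies to convex optimization with a linear model.

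**Corollary 4.3.** Consider minimizing $\mathbb E\max\{0,\gamma-Y\langle w,X\rangle\}$ over $\|w\|_2\le1$, where $\gamma\le\gamma_0$ and $d\ge\gamma^{-2}$. Every $r$-round protocol that attains excess risk $\gamma^2$ with probability $2/3$ for all $P$ obeys the bounds in Theorem 4.1(i) and (ii).

Both proofs are in §5.4.

## 5 Proofs of the Main Results

### 5.1 A Criterion for Many Rounds

Let $u=(u_0,u_1,\dots)$ be a finite sequence of independent random *keys*, each with finitely many values. Write $u_{<t}=(u_0,\dots,u_{t-1})$. Let the laws $P_u$ be supported on a common finite set of labeled examples.

**Definition 5.1.** The family $P_u$ is a *chain of length $R$, leakage $\eta>0$ and floor $e_0$* if there are laws $Q_1,\dots,Q_R$ on the same set, with $Q_t$ determined by $u_0,\dots,u_t$, such that:

(C1) for all $t\le R$, all values of $u_{<t}$, and every fixed $\phi$ with values in $[0,1]$,
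$$\mathbb E\big[\,|P_u\phi-Q_t\phi|\ \big|\ u_{<t}\big]\le\eta;$$

(C2) for all values of $u_{<R}$ and every fixed classifier $h$,
$$\mathbb E\big[(e_0-\mathrm{err}_{P_u}(h))_+\ \big|\ u_{<R}\big]\le2\eta.$$

The law $Q_t$ is the null for round $t$. A query chosen with knowledge of $u_{<t}$ may reveal $u_t$, but almost nothing about later keys.

**Lemma 5.2.** If a protocol with $R-1$ rounds learns such a chain with error $\epsilon\le e_0-20\eta$, then $N>1/(100R\eta)$.

The proof is in §A.1.

### 5.2 Proof of Theorem 3.1

Let $R=r+1$ and $\ell=\lfloor d/(r+7)\rfloor$. If $\ell=0$, the stated error is negative and there is nothing to prove. Otherwise put $M=2^\ell$ and $m=3\ell$. Let $u_0$ be constant, let $u_1,\dots,u_{R+1}$ be uniform on $\{0,\dots,M-1\}^m$, and set
$$w=\sum_{j=1}^{R+1}M^{R+1-j}u_j .$$
Let $P_u$ be the law (3.1). Since $V\le mM^{R+1}<4^\ell M^{R+1}$, the vector $X$ needs at most $3\ell+2\ell+(r+2)\ell\le d$ coordinates. Define $Q_t=\mathbb E[P_u\mid u_0,\dots,u_t]$.

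*Verification of (C1).* Fix $u_{<t}$ and $\phi$. The unknown part of $w$ is
$$v=\sum_{j\ge t}M^{R+1-j}u_j,$$
which is uniform on $\{0,\dots,K-1\}^m$ with $K=M^{R+2-t}$. Averaging over $Y$ gives
$$P_u\phi=F(v):=\mathbb E_g\, f_g(\langle v,g\rangle),$$
where $g$ is uniform on $\{0,1\}^m$ and the functions $f_g:\mathbb Z\to[0,1]$ do not depend on $v$.

Form $v^*$ from $v$ by keeping $u_t$ and resampling the later keys. The pairs $(v_i,v_i^*)$ are independent across $i$, and $|v_i-v_i^*|<K/M$. With $g'$ an independent copy of $g$,
$$
\begin{aligned}
\mathbb E(P_u\phi-Q_t\phi)^2&=\mathbb E F(v)^2-\mathbb E F(v)F(v^*)\\
&=\mathbb E_{g,g'}\,\mathbb E\Big[f_g(\langle v,g\rangle)\big\{f_{g'}(\langle v,g'\rangle)-f_{g'}(\langle v^*,g'\rangle)\big\}\Big].
\end{aligned}\tag{5.1}
$$

With probability $1-(3/4)^m$ there is an index $i$ with $g_i=0$ and $g_i'=1$. Fix such $g,g',i$, and condition on $(v_j,v_j^*)$ for all $j\ne i$. Then $f_g(\langle v,g\rangle)$ is a constant in $[0,1]$. The arguments of $f_{g'}$ are $v_i+c$ and $v_i^*+c^*$, for constants with $|c-c^*|\le mK/M$. Each of $v_i,v_i^*$ is uniform on $K$ consecutive integers, so the laws of the two arguments are within $m/M$ in total variation.

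The remaining pairs $(g,g')$ contribute at most their probability. Hence (5.1) is at most
$$(3/4)^{3\ell}+3\ell\,2^{-\ell}\le(3\ell+1)2^{-\ell}=:\eta^2 ,$$
and (C1) follows by Cauchy–Schwarz.

*Verification of (C2).* Under $Q_R$, the key $u_{R+1}$ is averaged out. Given $G\ne0$, the law of $\langle w,G\rangle$ is then a mixture of uniform laws on $M$ consecutive integers. Adding one changes it by at most $1/M$ in total variation. The laws of $X$ given $Y=1$ and given $Y=-1$ are thus within $2^{-m}+1/M\le2\cdot2^{-\ell}$.

Consequently every $h$ has $\mathrm{err}_{Q_R}(h)\ge e_0:=\frac12-2^{-\ell}$. Applying (C1) with $t=R$ to $\phi=\mathbf 1\{h(x)\ne y\}$ gives (C2).

*Conclusion.* We have $2^{\ell/2}>H/\sqrt2$ and $d\ge8\ell$, so $\eta<\sqrt{8\ell}/H\le\sqrt d/H$. Since $2^{-\ell}\le\eta$,
$$e_0-20\eta\ge\tfrac12-21\sqrt d/H,\qquad 100R\eta\le300(r+1)\ell/H\le300d/H.$$
Lemma 5.2 completes the proof. ∎

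### 5.3 Proof of Theorem 4.1

We build one family and then choose its parameters in three ways.

**Blocks.** Fix integers $m,k\ge1$ and $B\ge2$. A *block* is a matrix $z\in\{\pm1\}^{m\times B}$. A key $v\in\{1,\dots,B\}^m$ selects one entry in each row. Define
$$S_v(z)=\sum_{i=1}^m z_{i,v(i)},\qquad \chi_v(z)=\prod_{i=1}^m z_{i,v(i)}.$$

Let $\rho(S)$ be, up to sign, a product of $k$ factors $S-c$ with integers $|c|\le m$. Write $\rho_v=\rho\circ S_v$. We call $\rho$ *admissible* if
$$\rho_v\ge0,\qquad \rho_v(z)=0\ \Rightarrow\ \chi_v(z)=1,\qquad \theta:=\mathbb P(\rho_v=0\mid\chi_v=1)>0,$$
where the probability is for a uniform block. These conditions do not depend on $v$. The values of $\rho_v$ are integers in $[0,(2m)^k]$.

**The distribution.** Let $R=r+1$. An input $x$ consists of two blocks $x_j^+,x_j^-$ at each level $j=0,\dots,R$. The keys $u_0,\dots,u_R$ are independent and uniform. Given the label $y$, call $a_j=x_j^{y}$ the *supporting* block and $o_j=x_j^{-y}$ the *opposing* block of level $j$.

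Set $\sigma_j=1$ if $j<R$ and $\rho_{u_{j+1}}(o_{j+1})=0$. Set $\sigma_j=-1$ otherwise. Define
$$O_0=\frac2\theta\mathbf 1\{\rho_{u_0}(o_0)=0\},\qquad O_j=1+\chi_{u_j}(o_j)\quad(j\ge1),\qquad A_j=1+\sigma_j\chi_{u_j}(a_j).$$

The product of any subcollection of these factors is a probability density with respect to the uniform law of $(x,y)$. To see this, fix $y$, integrate out the supporting blocks, and then integrate out the opposing blocks. Let
$$P_u\ \text{have density}\ \prod_{j=0}^R O_jA_j,\qquad Q_t\ \text{have density}\ \prod_{j=0}^{t}O_j\prod_{j=0}^{t-1}A_j. \tag{5.2}$$
The law $Q_t$ depends only on $u_0,\dots,u_t$.

In words, whenever $\rho$ is positive on an opposing block, the supporting block one level earlier receives parity $-1$. This makes $\rho$ positive there too, and the earlier level will carry more weight.

**Lemma 5.3.** Suppose $B^{k/2}(3m)^{6kr}\le1/\gamma$ and $d\ge\gamma^{-2}$. There is an injective map from inputs to the unit ball of $\mathbb R^d$, independent of $u$, under which every $P_u$ has margin $\gamma$.

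**Lemma 5.4.** The family (5.2) is a chain of length $R$, leakage $12RB^{-m/2}$ and floor $\frac12\theta^{2R+1}$.

The proofs are in §A.2 and §A.3. Combining Lemmas 5.2 and 5.4 with $R\le2r$, an $r$-round protocol that learns this family with error $\epsilon$ satisfies
$$\epsilon\le\tfrac12\theta^{2r+3}-480\,r\,B^{-m/2}\quad\Longrightarrow\quad N>\frac{B^{m/2}}{4800\,r^2}. \tag{5.3}$$

Below, $\gamma_0$ is small enough for each inequality to hold uniformly over the stated range of $r$. We use $2r+3\le5r$. We also use that, when $4\mid m$, we have $\chi_v=1$ exactly when $4\mid S_v$.

*Part (i).* Put $J=\gamma^{-1/(13r)}$, so $J\ge L^2$. Take $B=2$, $k=2$ and $\rho(S)=S^2$. Let $m$ be the largest multiple of $4$ with $3m\le J$, so $m\ge J/4$. Then $\rho$ is admissible, with
$$\theta=2\binom m{m/2}2^{-m}\ge m^{-1/2}.$$
Lemma 5.3 applies because $2(3m)^{12r}\le J^{13r}=1/\gamma$. Moreover,
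$$\tfrac12\theta^{2r+3}\ge\tfrac12J^{-5r/2}\ge\tfrac12\gamma^{1/5},\qquad 480r\,2^{-m/2}\le480L\,2^{-L^2/8}\le\gamma.$$
Thus (5.3) applies to $\epsilon\le\gamma$ and gives $N>2^{J/8}/(4800r^2)\ge e^{J/20}$.

*Part (ii).* Take $k=1$, $\rho(S)=m-S$, $B=\lfloor1/\gamma\rfloor$ and $m=\lfloor L/(12r)\rfloor$. Then $m\ge4$ and $m\ge L/(15r)$. The polynomial is admissible, with $\theta=2^{1-m}$.

Since $3m\le2^m$, we have $B^{1/2}(3m)^{6r}\le\gamma^{-1/2}2^{L/2}\le1/\gamma$, so Lemma 5.3 applies. Also
$$\tfrac12\theta^{2r+3}\ge2^{-5rm}\ge\gamma^{5/12},\qquad 480rB^{-m/2}\le480rB^{-2}\le\gamma.$$
Now (5.3) gives $N>B^{m/2}/(4800r^2)\ge\gamma^{-m/3}\ge e^{L^2/(45r)}$.

*Part (iii).* Put $\kappa=L/(24r\ln L)$, so $\kappa\ge25\ln L$. Let $k$ be the largest integer at most $\kappa$ with $k\equiv2\pmod4$. Let $m$ be the largest multiple of $4$ at most $k^2/(6\ln L)$. Then
$$k\ge0.9\kappa,\qquad m\ge k,\qquad m\ge\frac{k^2}{7\ln L},\qquad 3m\le L^2.$$
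Take
$$B=\lfloor e^{L/k}\rfloor,\qquad \rho(S)=\prod_{|i|\le(k-2)/4}(S-4i)^2 .$$
This polynomial is admissible and has degree $k$. If $\chi_v=1$ and $\rho_v>0$, then $|S_v|>k$. Hoeffding's inequality therefore gives
$$1-\theta\le4e^{-k^2/(2m)}\le4L^{-3}.$$

Lemma 5.3 applies because $\frac k2\ln B+6kr\ln(3m)\le\frac L2+12kr\ln L\le L$. Since $\ln B\ge L/(2k)$,
$$\frac m2\ln B\ge\frac{kL}{28\ln L}\ge\frac{L^2}{750\,r\ln^2L}\ge0.8L .$$
It follows that
$$\tfrac12\theta^{2r+3}-480rB^{-m/2}\ge\tfrac12-10rL^{-3}-480re^{-0.8L}\ge\tfrac12-\tfrac1L .$$
Finally, (5.3) gives
$$\ln N>\frac{L^2}{750\,r\ln^2L}-\ln(4800r^2)\ge\frac{L^2}{800\,r\ln^2L}.\qquad ∎$$

### 5.4 Proofs of Theorem 4.2 and Corollary 4.3

*Theorem 4.2.* Use (5.2) with $\rho(S)=m-S$, $m=\lfloor(\ln d)/(10r)\rfloor$ and $B=\lceil\sqrt d\rceil$. Then $m\ge4$ and $m\ge(\ln d)/(12.5r)$. The features are the bits of $x$, recoded in $\{0,1\}$ and padded. They fit in dimension $d$ because $2(r+2)m\le\ln d$.

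Consider the list that scans the levels $0,\dots,R$ in order. At level $j$ it outputs $+1$ if a selected entry of $x_j^+$ is $-1$. It then outputs $-1$ if a selected entry of $x_j^-$ is $-1$. Its length is $2(r+2)m\le\ln d$, and a block triggers a test exactly when $\rho$ is positive on it.

Under $P_u$, the opposing block of level $0$ triggers no test. Any later opposing block that triggers a test is preceded by a supporting block that does. The last supporting block always triggers one. Hence the list outputs $Y$.

We have $\frac12\theta^{2r+3}\ge2^{-5rm}\ge d^{-1/2}$ and $480rB^{-m/2}\le480r/d$. For large $d$, (5.3) applies with $\epsilon=1/d$ and yields
$$N>\frac{d^{m/4}}{4800r^2}\ge d^{m/5}\ge e^{(\ln d)^2/(63r)}.\qquad ∎$$

*Corollary 4.3.* If $P$ has margin $\gamma$, the minimum risk is zero. An example misclassified by $\mathrm{sign}\langle w,\cdot\rangle$ has loss at least $\gamma$. Risk at most $\gamma^2$ therefore implies error at most $\gamma$, and Theorem 4.1 applies. ∎

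### 5.5 Proof of Proposition 3.2

Maintain $\widehat w$ and a bound $A\ge\|w-\widehat w\|_\infty$, starting from $\widehat w=0$ and $A=2^p$. In each round, query for $i=1,\dots,m$ the function
$$\phi_i=\frac{(2G_i-1)\big(V-\mathbf 1\{Y=1\}-\langle\widehat w,G\rangle\big)}{mA},$$
clipped to $[-1,1]$. The clipping is inactive under (3.1), and $P\phi_i=(w_i-\widehat w_i)/(2mA)$.

Add $2mA$ times the answer to $\widehat w_i$. This replaces $A$ by $2m\tau A$. With $\tau=2^{-\lceil(p+2)/r\rceil}/(2m)$, we have $A\le1/4$ after $r$ rounds, and rounding recovers $w$. The protocol makes $rm$ queries. ∎

## 6 Conclusion

Learning linear separators on the Boolean cube with polynomial resources requires a nearly linear number of rounds, whether the data are accessed through statistical queries, private messages or short messages. A large margin does not make a constant number of rounds sufficient. Two quantitative questions remain: the exact exponent of $d$ for general separators, and whether the round complexity with margin $\gamma$ is polylogarithmic or polynomial in $1/\gamma$.

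## Appendix A: Proofs of Auxiliary Results

### A.1 Proof of Lemma 5.2

Suppose $N\le1/(100R\eta)$, and draw $u$ at random. We compare the real execution with an *ideal* one whose round $t$ is generated from $Q_t$. Fix the public coins and the server's coins; all bounds will be uniform in them.

In the ideal execution, the history before round $t$ will be independent of $(u_t,u_{t+1},\dots)$ given $u_{<t}$. The same holds for the output with $t=R$. By (C2) and Markov's inequality, the ideal output has error at most $e_0-20\eta$ with probability at most $1/10$.

It suffices to couple the executions so that they differ with probability at most $1/5$. The protocol then succeeds with probability at most $3/10$ on average over $u$, and hence for some fixed $u$. This is a contradiction.

*Statistical queries.* The ideal execution answers a round-$t$ query with $Q_t\phi$. The real oracle gives the same answer when it is within $\tau$ of $P_u\phi$, and answers $P_u\phi$ otherwise. Apply (C1) to $(1+\phi)/2$. Given the ideal history and $u_{<t}$, the ideal answer is invalid with probability at most $2\eta/\tau$. The executions thus differ with probability at most $2T\eta/\tau\le1/50$.

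*Local privacy.* Fix a transcript of the first $t-1$ rounds that has positive probability for some data set. For user $i$ and an example $\xi$, let $\lambda_{i,z}(\xi)$ be the probability of the following event over her private coins. Holding $\xi$ and hearing this transcript, she sends her recorded messages and then sends $z$ in round $t$. Put $\lambda_i=\sum_z\lambda_{i,z}$.

The probability of any transcript through round $t$ factors as $\prod_i\lambda_{i,z_i}(\xi_i)$. Privacy passes to prefixes of the transcript. Cancelling the other users' factors therefore shows
$$\max\lambda_{i,z}\le e^\alpha\min\lambda_{i,z},\qquad \min\lambda_i>0. \tag{A.1}$$

In the real execution, given $u$ and the transcript so far, the round-$t$ messages are independent. User $i$ sends $z$ with probability $P_u\lambda_{i,z}/P_u\lambda_i$. In the ideal execution, let them be independent with probabilities $Q_t\lambda_{i,z}/Q_t\lambda_i$. This rule uses only $u_0,\dots,u_t$, and it produces only transcripts that have positive probability for some data set.

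For nonnegative sequences $(a_z),(b_z)$ with positive sums $a,b$,
$$\frac12\sum_z\Big|\frac{a_z}a-\frac{b_z}b\Big|\le\frac1b\sum_z|a_z-b_z|.$$
By (A.1), $Q_t\lambda_i\ge\sum_z\min\lambda_{i,z}\ge e^{-\alpha}\sum_z\max\lambda_{i,z}$. The total variation distance between the two laws of user $i$'s message is therefore at most
$$e^\alpha\,\frac{\sum_z|P_u\lambda_{i,z}-Q_t\lambda_{i,z}|}{\sum_z\max\lambda_{i,z}} .$$

Given the ideal history and $u_{<t}$, the functions $\lambda_{i,z}$ are fixed and the remaining keys have their original law. By (C1), applied to each nonzero $\lambda_{i,z}$ divided by its maximum, the last display has expectation at most $e^\alpha\eta$.

Couple the executions round by round until they first differ. Summing over users and rounds, they differ with probability at most
$$Rne^\alpha\eta\le1/100. \tag{A.2}$$

*Bounded communication.* Let each user, independently with probability $1/(10n)$, ignore her example and send uniform bits throughout. Extend the protocol arbitrarily, within the bit budget, to previously unreachable transcripts. This changes the execution with probability at most $1/10$.

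Each user's factor in the probability of a transcript now lies in $[2^{-b}/(10n),1]$. The modified protocol is thus private with $e^\alpha=10n2^b$. The left side of (A.2) becomes $10Rn^22^b\eta\le1/10$, so the total is at most $1/5$. ∎

### A.2 Proof of Lemma 5.3

Put $\Lambda=(2m)^k+1$ and
$$F_u(x)=\sum_{j=0}^R\Lambda^{R-j}\big[\rho_{u_j}(x_j^+)-\rho_{u_j}(x_j^-)\big].$$
Take $(x,y)$ in the support of $P_u$. Let $j^*$ be the first level with $\rho_{u_j}(o_j)>0$, or $R+1$ if there is none. The factor $O_0$ ensures $j^*\ge1$.

By definition $\sigma_{j^*-1}=-1$. Hence $a_{j^*-1}$ has parity $-1$, and admissibility gives $\rho_{u_{j^*-1}}(a_{j^*-1})\ge1$. Therefore
$$yF_u(x)\ge\Lambda^{R-j^*+1}-(\Lambda-1)\sum_{j=j^*}^R\Lambda^{R-j}=1 .$$

Let $\Phi(x)$ concatenate the tensors $(1,z)^{\otimes k}$ over all blocks $z$ of $x$. This map is injective and takes values in $\{\pm1\}^D$, where $D=2(R+1)(mB+1)^k$.

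Each factor $S_v(z)-c$ is a linear form in $(1,z)$ whose coefficient vector has norm at most $2m$. Thus $F_u=\langle w_u,\Phi\rangle$ with
$$\|w_u\|_2\le\sqrt2\,(2m)^k\Big(\sum_{j=0}^R\Lambda^{2j}\Big)^{1/2}\le2(3m)^{k(R+1)} .$$
Using $R+1\le3r$ and $5\sqrt r\le3^{2r}$,
$$2\sqrt D\,(3m)^{k(R+1)}\le5\sqrt r\,(3mB)^{k/2}(3m)^{3kr}\le B^{k/2}(3m)^{6kr}\le1/\gamma .$$
In particular $D\le\gamma^{-2}\le d$. The map $\Phi/\sqrt D$, padded with zeros, gives margin at least $1/(\sqrt D\|w_u\|_2)\ge\gamma$. ∎

### A.3 Proof of Lemma 5.4

*Verification of (C1).* Fix $t\ge1$, $u_{<t}$ and $\phi$. Pass from $Q_t$ to $P_u$ by inserting one factor at a time, in the order
$$O_{t+1},\dots,O_R,\ A_t,\dots,A_R .$$
There are at most $2R$ steps. Each multiplies the current density $f$ by $1+\sigma\chi_{u_j}(z)$ for some $j\ge t$. Either $z=o_j$ and $\sigma=1$, or $z=a_j$ and $\sigma=\sigma_j$.

In the coordinates $(y,(a_i),(o_i))$, neither $f$ nor $\sigma$ depends on $z$. Indeed, $o_j$ occurs only in $O_j$ and $A_{j-1}$, and the latter is absent when $O_j$ is inserted. The block $a_j$ occurs only in $A_j$.

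Fix all keys except $v=u_j$. Write $f=f_0f_v$, where $f_v$ is the product of those of $O_j,A_{j-1}$ that are already present. Then $0\le f_v\le4$, and $f_0$ is the density of a law $\nu$ that does not involve $v$. The step changes the expectation of $\phi$ by
$$\Delta_v=\nu(\phi\,\psi_v),\qquad \psi_v=f_v\,\sigma\,\chi_v(z).$$

Under $\nu$, the block $z$ is uniform given the other coordinates. Distinct keys give distinct parities of $z$, so the functions $\psi_v$ are orthogonal in $L^2(\nu)$.

Now localize as in Fan et al. (2018). For any nonempty set $\mathcal C$ of keys, the squared $\chi^2$-type distance between the laws before and after the step, both mixed over $\mathcal C$, satisfies
$$\Big\|\frac1{|\mathcal C|}\sum_{v\in\mathcal C}\psi_v\Big\|_{L^2(\nu)}^2\le\frac{16}{|\mathcal C|}.$$
Apply this to $\mathcal C_+=\{v:\Delta_v\ge0\}$ and $\mathcal C_-=\{v:\Delta_v<0\}$. Since $\|\phi\|_{L^2(\nu)}\le1$, Cauchy–Schwarz gives
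$$\frac1{B^m}\sum_v|\Delta_v|\le\frac{4\big(\sqrt{|\mathcal C_+|}+\sqrt{|\mathcal C_-|}\big)}{B^m}\le6B^{-m/2}.$$
Averaging over the remaining keys and summing over the steps proves (C1) with $\eta=12RB^{-m/2}$.

*Verification of (C2).* Let $P_u'$ be obtained from $P_u$ by changing $\sigma_R$ to $+1$. Then $Q_R=(P_u+P_u')/2$.

Let $Z$ be the set of inputs for which $\rho$ vanishes on all $2R+2$ blocks, each evaluated with its own key. Its uniform measure is $(\theta/2)^{2R+2}$. On $Z$, every parity and every $\sigma_j$ of $P'_u$ equals $1$. The density of $P_u'$ there is $2^{2R+2}/\theta$ for both labels.

So $P_u'(Z)=\theta^{2R+1}$, and on $Z$ the label is uniform given the input. Every classifier $h$ therefore has $\mathrm{err}_{P_u'}(h)\ge e_0:=\frac12\theta^{2R+1}$. Hence
$$e_0-\mathrm{err}_{P_u}(h)\le\mathrm{err}_{P_u'}(h)-\mathrm{err}_{P_u}(h)=2\big[\mathrm{err}_{Q_R}(h)-\mathrm{err}_{P_u}(h)\big].$$
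Applying (C1) with $t=R$ gives (C2). ∎
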